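\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\uz}{\mathbf{z}}
\newcommand{\et}{\quad\text{and}\quad}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform approximation by algebraic numbers]
{Uniform approximation to real numbers by algebraic numbers of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniform exponent of approximation to a transcendental real number by algebraic numbers of degree at most $n$ does not exceed $2n-1$. This goes back to Davenport and Schmidt, and the later improvements all have the form $2n-o(n)$. We show that the coefficient $2$ can be lowered: the exponent is always at most $(9n-4)/5$. For every transcendental real number outside Mahler's class $T$, we deduce a gain of a constant factor in the estimates of Davenport and Schmidt for polynomial approximation, for simultaneous approximation to successive powers, and for approximation by algebraic integers. The main tool is an upper bound for the height of a relation of least degree between three polynomials which are small at the same point.
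\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be a positive integer and let $\xi$ be a transcendental real number. We write $\|P\|$ for the largest absolute value of the coefficients of a polynomial $P$, and we put $H(\alpha)=\|P\|$ when $P$ is the minimal polynomial over $\bZ$ of an algebraic number $\alpha$. Following Y.~Bugeaud and M.~Laurent \cite{BL}, the \emph{uniform exponent of approximation to $\xi$ by algebraic numbers of degree at most $n$} is the supremum $\hw_n^*(\xi)$ of the real numbers $w$ such that, for each sufficiently large $X$, some algebraic number $\alpha$ of degree at most $n$ satisfies
\[
 H(\alpha)\le X \et |\xi-\alpha|\le H(\alpha)^{-1}X^{-w}.
\]
Three other exponents are closely related to it. We denote by $\hw_n(\xi)$, respectively $w_n(\xi)$, the supremum of the $w$ for which the conditions
\begin{equation}
\label{eq:system}
 \|P\|\le X \et |P(\xi)|\le X^{-w}
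\end{equation}
have a non-zero solution $P\in\bZ[x]$ of degree at most $n$ for each sufficiently large $X$, respectively for arbitrarily large $X$. We denote by $\hl_n(\xi)$ the supremum of the $\lambda$ for which the conditions
\begin{equation}
\label{eq:simult}
 |z_0|\le X \et L(\uz):=\max_{1\le j\le n}|z_0\xi^j-z_j|\le X^{-\lambda}
\end{equation}
have a non-zero solution $\uz=(z_0,\dots,z_n)\in\bZ^{n+1}$ for each sufficiently large $X$. Almost all $\xi$ have $\hw_n^*(\xi)=\hw_n(\xi)=n$ and $\hl_n(\xi)=1/n$. A basic problem of the theory is to find how much larger these three exponents can be (see \cite[\S2]{Bu}).

In 1969, H.~Davenport and W.~M.~Schmidt \cite{DS} proved that, for $n\ge 2$,
\begin{equation}
\label{eq:DS}
 \hw_n^*(\xi)\le \hw_n(\xi)\le 2n-1 \et \hl_n(\xi)\le 1/\lfloor n/2\rfloor.
\end{equation}
From the second estimate they derived a result of approximation to $\xi$ by algebraic integers of degree at most $n$, with an exponent close to $n/2$. For $n=2$, the largest value of both $\hw_2^*$ and $\hw_2$ is now known to be $(3+\sqrt5)/2$ (see \cite{AR,BL,R}). For $n\ge 3$, the bound $2n-1$ was first improved by Y.~Bugeaud and J.~Schleischitz \cite{BS}, and then by Schleischitz \cite{Sc}, in each case by a bounded amount. The best published estimates are those of A.~Po\"els \cite{P}, namely $\hw_n(\xi)\le 2n-2$ for $n\ge 4$ and
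\[
 \hw_n(\xi)\le 2n-n^{1/3}/3
\]
for large $n$. To our knowledge, no better bound valid for all $\xi$ was available for $\hw_n^*(\xi)$. On the dual side, A.~Po\"els and D.~Roy \cite{PR} showed that $1/\hl_n(\xi)\ge n/2+a\sqrt n$ for a constant $a>0$. Thus it remained open whether the leading coefficient can be improved for any of the three exponents. Our main result answers this question for $\hw_n^*$.

\begin{theorem}
\label{thm:star}
For each integer $n\ge 3$ and each transcendental real number $\xi$, we have
\[
 \hw_n^*(\xi)\le \frac{9n-4}{5}.
\]
\end{theorem}

This is smaller than $2n-2$ as soon as $n\ge 7$. We have no reason to think that the coefficient $9/5$ is optimal.

To state the consequences for the other exponents, put $\sigma=\limsup w_n(\xi)/n$. In Mahler's classification, $\xi$ is an $S$-number if $\sigma$ is finite, a $U$-number if some $w_n(\xi)$ is infinite, and a $T$-number otherwise.

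\begin{theorem}
\label{thm:S}
Let $\xi$ be a transcendental real number which is not a $T$-number. There exists $\theta$ with $1<\theta<2$ such that
\[
 \limsup_{n\to\infty}\frac{\hw_n(\xi)}{n}\le\theta
 \et
 \limsup_{n\to\infty}\, n\hl_n(\xi)\le 1+\frac{2\sqrt{\theta-1}}{\theta}<2.
\]
For an $S$-number, one may take $\theta=2-1/(5\sigma+5)$. Moreover, there exists $c=c(\xi)>1/2$ such that, for each sufficiently large $n$, infinitely many algebraic integers $\alpha$ of degree at most $n$ satisfy $|\xi-\alpha|\le H(\alpha)^{-cn}$.
\end{theorem}

The new case is that of $S$-numbers, because $U$-numbers have $\hw_n(\xi)=n+\cO(1)$ by \cite{BS}. We do not know whether Theorem \ref{thm:S} extends to $T$-numbers.

The bound $2n-1$ comes from the resultant of two polynomials, a determinant of order $2n$. With three or more polynomials one can form smaller determinants, but these may vanish. Schleischitz \cite{Sc} obtained much stronger bounds under an unproved hypothesis of linear independence, while Po\"els \cite{P} proved non-vanishing for determinants of order slightly less than $2n$. Here we make use of the vanishing instead. It provides a relation $S_1P_1+S_2P_2+S_3P_3=0$ whose coefficients have small degree. We show that they also have small height, and that $S_1(\xi)$ is very small. As this happens at every scale, an argument in the style of Gel'fond's criterion leads to a contradiction.

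Section \ref{sec:poly} restates the problem in terms of irreducible polynomials and gathers two classical estimates. The bound for the height of a relation is proved in Section \ref{sec:rel}, and applied in Section \ref{sec:i} to obtain Theorem \ref{thm:star}. Reducible polynomials and Theorem \ref{thm:S} are the subject of Section \ref{sec:ii}.

\section{The main result in polynomial framework}
\label{sec:poly}

From now on, $\xi$ is a transcendental real number and $n\ge 3$ is an integer. Unless otherwise stated, implied constants depend only on $\xi$ and $n$. We write $\bZ[x]_{\le k}$ for the set of integer polynomials of degree at most $k$. An \emph{irreducible polynomial} means a non-constant irreducible element of $\bZ[x]$, and two polynomials are \emph{coprime} if they have no common root.

Let $\hw_n^{\irr}(\xi)$ be the supremum of the $w$ for which \eqref{eq:system} has an irreducible solution $P\in\bZ[x]_{\le n}$ for each sufficiently large $X$. If $P$ is the minimal polynomial of an algebraic number $\alpha$ of degree at most $n$ with $|\xi-\alpha|\le 1$, then $|P(\xi)|\ll H(\alpha)|\xi-\alpha|$. Therefore
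\[
 \hw_n^*(\xi)\le \hw_n^{\irr}(\xi)\le \hw_n(\xi),
\]
and Theorem \ref{thm:star} is contained in the first part of the next statement.

\begin{theorem}
\label{thm:main}
With the above notation, the following holds.
\begin{itemize}
\item[(i)] We have $\hw_n^{\irr}(\xi)\le (9n-4)/5$.
\item[(ii)] For each integer $g$ with $1\le g\le n-2$, we have
\[
 \hw_n(\xi)\le \max\Big\{2n-g-2,\ \frac{9n-4}{5}+w_g(\xi)\Big\}.
\]
\end{itemize}
\end{theorem}

For a non-zero $P\in\bZ[x]$ with Mahler measure $M(P)$, we put
\[
 h(P)=\log M(P)\ge 0 \et t(P)=h(P)-\log|P(\xi)|.
\]
Both $h$ and $t$ turn products into sums, and $t$ vanishes on constants. When $P$ has degree at most $2n$, we have $h(P)=\log\|P\|+\cO(1)$. Multiplying $P$ by $x$, $x-1$ or $x+1$ leaves $h(P)$ unchanged and modifies $t(P)$ by $\cO(1)$.

\begin{lemma}
\label{lem:det}
Let $1\le N\le 2n$, let $Q_1,\dots,Q_N\in\bZ[x]_{\le N-1}$ be linearly independent, and let $\Delta$ be the determinant of their coefficients. Then
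\[
 0\le \log|\Delta|\le \sum_{i=1}^N h(Q_i)-\min_{1\le i\le N}t(Q_i)+\cO(1).
\]
\end{lemma}

\begin{proof}
The determinant is a non-zero integer. It is unchanged if we replace the constant coefficient of each $Q_i$ by $Q_i(\xi)$. Expanding along these entries gives the upper bound.
\end{proof}

Applied to the Sylvester determinant, this gives the familiar estimate
\begin{equation}
\label{eq:res}
 \min\{t(P),t(Q)\}\le \deg(P)h(Q)+\deg(Q)h(P)+\cO(1)
\end{equation}
for coprime non-constant $P,Q\in\bZ[x]_{\le n}$ (compare with \cite[Lemma 8]{DS}). For a non-constant $S\in\bZ[x]$, let $t^*(S)$ denote the largest value of $t(G)$ over the irreducible factors $G$ of $S$. The next lemma is the form of Gel'fond's argument that we need.

\begin{lemma}
\label{lem:gelfond}
Let $S,S'\in\bZ[x]_{\le n}$ be non-constant, with $t^*(S)<t^*(S')$. Then
\[
 -\log|S(\xi)|\le \deg(S)h(S')+(\deg(S')-1)h(S)+\cO(1).
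\]
\end{lemma}

\begin{proof}
Choose an irreducible factor $G'$ of $S'$ with $t(G')=t^*(S')$. Each irreducible factor $G$ of $S$ has $t(G)<t(G')$, and so is coprime to $G'$. By \eqref{eq:res}, it satisfies
\[
 t(G)\le \deg(G)h(S')+\deg(S')h(G)+\cO(1).
\]
Summing over these factors with multiplicities, we get the same inequality with $S$ in place of $G$. It remains to subtract $h(S)$ from both sides.
\end{proof}

\section{Relations between three polynomials}
\label{sec:rel}

We start with two facts of linear algebra. Davenport and Schmidt use them in \cite{DS} to bound the height of a linear recurrence.

\begin{lemma}
\label{lem:minors}
\begin{itemize}
\item[(a)] Let $A$ be an integer matrix with $N$ columns and linearly independent rows, and let $K$ be a matrix whose $r$ columns form a basis of the lattice $\bZ^N\cap\ker A$. For each set $J$ of $r$ indices, the minor of $K$ on the rows in $J$ is, in absolute value, at most the minor of $A$ on the columns outside $J$.
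\item[(b)] Let $S\in\bZ[x]_{\le n}$ be non-zero and let $1\le r\le n$. The matrix of coefficients of $S,xS,\dots,x^{r-1}S$ has a minor of order $r$ with absolute value $\gg M(S)^r$.
\end{itemize}
\end{lemma}

\begin{proof}
By the duality of Grassmann coordinates, there is a non-zero rational number $q$ such that each maximal minor of $A$ is $\pm q$ times the complementary minor of $K$. The maximal minors of $K$ are relatively prime, so $q$ is an integer. This proves (a). In (b), the largest absolute value of the minors is a continuous function of $S\in\bR[x]_{\le n}$, homogeneous of degree $r$, which vanishes only at $S=0$. So it is $\gg\|S\|^r$.
\end{proof}

The following result is our main tool. Its algebraic part, the description of the relations of small degree, belongs to the theory of $\mu$-bases of D.~Cox, T.~Sederberg and F.~Chen \cite{CSC}. We include the short proof of what we need from that theory.

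\begin{prop}
\label{prop:rel}
Let $Q_1,Q_2,Q_3\in\bZ[x]$ be pairwise coprime polynomials of degree $n$. There exist an integer $\mu$ with $0\le\mu\le n/2$ and non-zero polynomials $S_1,S_2,S_3\in\bZ[x]_{\le\mu}$ such that
\begin{equation}
\label{eq:rel}
 S_1Q_1+S_2Q_2+S_3Q_3=0,
\end{equation}
and such that the number $s=\max_i\big(h(S_i)+h(Q_i)\big)$ satisfies
\begin{equation}
\label{eq:key}
 (n-2\mu)s\le (n-\mu)\sum_{i=1}^3h(Q_i)-\min_{1\le i\le3} t(Q_i)+\cO(1).
\end{equation}
\end{prop}

\begin{proof}
Let $\mu$ be the smallest integer for which \eqref{eq:rel} has a non-zero solution in $(\bZ[x]_{\le\mu})^3$. For a solution of degree at most $k$, there are $3(k+1)$ unknowns and $n+k+1$ equations. Taking $k=\lfloor n/2\rfloor$ shows that $\mu\le n/2$. We choose a solution $(S_1,S_2,S_3)$ whose coefficients, taken together, are relatively prime. By minimality of $\mu$, the $S_i$ have no common root and their largest degree is $\mu$. None of them is zero: for example, $S_3=0$ would make $S_1$ a non-zero multiple of $Q_2$, whose degree is $n>\mu$.

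Put $r=n-2\mu$. Let $A$ be the matrix with $2n-\mu$ rows whose columns are the coefficients of the $3(n-\mu)$ polynomials
\[
 x^jQ_i \qquad (1\le i\le 3,\ 0\le j<n-\mu).
\]
Its kernel consists of the triples $(T_1,T_2,T_3)$ of polynomials of degree less than $n-\mu$ with $\sum T_iQ_i=0$. For such a triple, we have
\[
 (S_1T_2-S_2T_1)Q_1=(S_2T_3-S_3T_2)Q_3.
\]
Both expressions in parentheses have degree less than $n$, and so they vanish because $Q_1$ and $Q_3$ are coprime of degree $n$. Thus $(T_1,T_2,T_3)=R\,(S_1,S_2,S_3)$ for a rational function $R$. As the $S_i$ have no common root, $R$ is a polynomial, of degree less than $r$. By Gauss's lemma, it has integer coefficients if the $T_i$ do. Therefore the triples $x^j(S_1,S_2,S_3)$ with $0\le j<r$ form a basis of the lattice of integer points in $\ker A$. In particular, $A$ has rank $3(n-\mu)-r=2n-\mu$, and its rows are linearly independent.

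If $r=0$, the matrix $A$ is square and \eqref{eq:key} follows from Lemma \ref{lem:det}. Suppose that $r\ge1$, and let $K$ be the matrix of the above basis. Choose $i$ with $s=h(S_i)+h(Q_i)$. The rows of $K$ corresponding to the columns $x^jQ_i$ of $A$ form the matrix of coefficients of $S_i,\dots,x^{r-1}S_i$. By Lemma \ref{lem:minors}(b), some $r$ of these rows give a minor of absolute value $\gg M(S_i)^r$. We remove the corresponding $r$ columns from $A$. By Lemma \ref{lem:minors}(a), the remaining determinant also has absolute value $\gg M(S_i)^r$. Then Lemma \ref{lem:det} gives
\[
 r\,h(S_i)\le (n-\mu)\sum_{l=1}^3h(Q_l)-r\,h(Q_i)-\min_l t(Q_l)+\cO(1),
\]
which is \eqref{eq:key}.
\end{proof}

\section{Proof of the first part of the main theorem}
\label{sec:i}

We argue by contradiction, and fix a real number $w$ with
\[
 (9n-4)/5<w<\hw_n^{\irr}(\xi).
\]
In this section, all decimal numbers are exact.

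For $Y\ge 0$, consider the minimum of $|P(\xi)|$ over the finitely many irreducible $P\in\bZ[x]_{\le n}$ with $h(P)\le Y$. This is a positive non-increasing step function of $Y$, bounded above by $e^{-wY}$ when $Y$ is large. So there is a sequence $(P_k)_{k\ge1}$ of irreducible polynomials of degree at most $n$ such that
\begin{itemize}
\item[(a)] the numbers $h_k=h(P_k)$ increase strictly to infinity,
\item[(b)] the numbers $|P_k(\xi)|$ decrease strictly,
\item[(c)] $-\log|P_k(\xi)|\ge wh_{k+1}$ for each sufficiently large $k$.
\end{itemize}
These polynomials are pairwise coprime, and the numbers
\[
 t_k=t(P_k) \et a_k=\frac{t_k}{1.8\,n}
\]
increase strictly to infinity.

\begin{lemma}
\label{lem:growth}
The difference $a_k-h_{k+1}$ tends to infinity with $k$. For each sufficiently large $k$, we have $a_k\le 1.25\,a_{k-1}$.
\end{lemma}

\begin{proof}
For large $k$, condition (c) and the estimate \eqref{eq:res} give
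\begin{equation}
\label{eq:two}
 h_k+wh_{k+1}\le t_k\le n(h_k+h_{k+1})+\cO(1).
\end{equation}
Eliminating $h_k$, we obtain $(n-1)t_k\ge n(w-1)h_{k+1}-\cO(1)$. As $w-1>1.8(n-1)$, the first assertion follows. The right inequality in \eqref{eq:two} then gives $1.8\,a_k\le a_{k-1}+a_k$ for large $k$, which is the second assertion.
\end{proof}

We will apply Proposition \ref{prop:rel} to triples $P_i,P_j,P_{j+1}$ for which the ratio $a_j/a_i$ is neither too large nor too close to $1$.

\begin{definition}
For a pair of indices $i<j$, put
\[
 u=\frac{a_{j-1}}{a_i}-1,\qquad v=\frac{a_j}{a_i}-1 \et p=0.2+u+v.
\]
We say that $(i,j)$ is of \emph{type I} if $u=0$ and $0.1\le v\le 0.25$, and of \emph{type II} if $u\le 0.1\le v\le 0.21$. In either case, we call it \emph{admissible}.
\end{definition}

Note that $p\le 0.45$ for a pair of type I, and $p\le 0.51$ for a pair of type II.

\begin{lemma}
\label{lem:next}
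For each sufficiently large $j$, there is a pair $(i',j')$ which is either of type I with $a_j\le a_{i'}\le 1.1\,a_j$, or of type II with $i'=j$.
\end{lemma}

\begin{proof}
Let $j'$ be the smallest index with $a_{j'}\ge 1.1\,a_j$, so that $a_j\le a_{j'-1}<1.1\,a_j$. If $a_{j'}\ge 1.1\,a_{j'-1}$, then $(j'-1,j')$ is of type I by Lemma \ref{lem:growth}. Otherwise $a_{j'}<1.21\,a_j$, and $(j,j')$ is of type II.
\end{proof}

For $0\le m<1/2$, we put $\varphi(m)=m/(1-2m)$. This increasing function satisfies
\begin{equation}
\label{eq:phi}
 \varphi(m)\ge 2m-0.1 \et \varphi(m)\ge 3m-0.3.
\end{equation}
Indeed, after multiplication by $1-2m$, the two differences become $4m^2-1.2m+0.1$ and $6m^2-2.6m+0.3$, and both have negative discriminant.

\begin{prop}
\label{prop:S}
Let $(i,j)$ be an admissible pair with $i$ sufficiently large. There exist a non-constant $S\in\bZ[x]$ and real numbers $m,b\ge0$ such that
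\begin{gather}
 \deg(S)\le mn,\qquad h(S)\le ba_i,\qquad
 -\log|S(\xi)|\ge(1.8\,nv-b)a_i-\cO(1), \label{eq:S}\\
 m\le 0.34,\qquad m(1+v)\le 3.3\,v,\qquad b\le p-(0.8-p)\varphi(m). \label{eq:mb}
\end{gather}
Moreover, we have $t(S)\ge 0.03\,a_i-\cO(1)$.
\end{prop}

\begin{proof}
We multiply $P_i$, $P_j$ and $P_{j+1}$ by powers of $x$, $x-1$ and $x+1$ respectively, so as to get polynomials $Q_1$, $Q_2$, $Q_3$ of degree exactly $n$. This preserves the values of $h$, and changes those of $t$ by $\cO(1)$. The $Q_l$ are pairwise coprime, since an irreducible polynomial $P$ with $h(P)>0$ has no root in $\{0,1,-1\}$. Let $\mu$, $S_1,S_2,S_3$ and $s$ be given by Proposition \ref{prop:rel}, and put
\[
 S=S_1,\qquad m=\mu/n \et b=(s-h_i)/a_i.
\]
The first two inequalities in \eqref{eq:S} are clear. For $l=2,3$, we have $|S_l(\xi)Q_l(\xi)|\ll e^{s-t_j}$, while $|Q_1(\xi)|\gg e^{h_i-t_i}$. Thus \eqref{eq:rel} gives
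\[
 -\log|S(\xi)|\ge (t_j-t_i)-(s-h_i)-\cO(1),
\]
and this is the third inequality because $t_j-t_i=1.8\,nva_i$.

After division by $n$, the estimate \eqref{eq:key} reads
\[
 (1-2m)s\le(1-m)(h_i+h_j+h_{j+1})-1.8\,a_i+\cO(1).
\]
Using first $s\ge h_{j+1}$ and then $s=h_i+ba_i$, we deduce that
\begin{align*}
 1.8\,a_i&\le (1-m)(h_i+h_j)+mh_{j+1}+\cO(1),\\
 (1-2m)ba_i&\le mh_i+(1-m)(h_j+h_{j+1})-1.8\,a_i+\cO(1).
\end{align*}
By Lemma \ref{lem:growth}, we may replace $h_i$, $h_j$, $h_{j+1}$ in the right hand sides by $a_i$, $a_{j-1}$, $a_j$ respectively. This also absorbs the terms $\cO(1)$ for large $i$, because $1-m\ge1/2$ and $a_{j-1}-h_j$ tends to infinity. Dividing by $a_i$, we obtain
\begin{align}
 m(1+u-v)&\le 0.2+u, \label{eq:m}\\
 (1-2m)b&\le (1-2m)p-(0.8-p)m. \label{eq:b}
\end{align}
Adding $m(0.1-u)\le 0.1-u$ to \eqref{eq:m} gives $m(1.1-v)\le 0.3$. For a pair of type II, this implies that $m\le 0.3/0.89<0.34$. For a pair of type I, \eqref{eq:m} directly gives $m\le 0.2/0.75<0.34$. In both cases we have
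\[
 11v(1.1-v)-(1+v)=(v-0.1)(10-11v)\ge0,
\]
and so $m(1+v)\le 3.3\,v$. As $m<1/2$, the last inequality in \eqref{eq:mb} follows from \eqref{eq:b}.

Finally, we have $b\le p\le0.51$, while $1.8\,nv\ge 0.54$ since $n\ge3$. Therefore $t(S)\ge-\log|S(\xi)|\ge0.03\,a_i-\cO(1)$. In particular, $S$ is not constant when $i$ is large.
\end{proof}

We can now conclude. Applying Lemma \ref{lem:next} repeatedly, each time to the second index of the last pair constructed, we get an infinite sequence of admissible pairs whose indices tend to infinity. Proposition \ref{prop:S} attaches a polynomial $S$ to each of them. Along this sequence $t(S)$ tends to infinity. So does $t^*(S)$, because $S$ has at most $n$ irreducible factors. Hence there are consecutive pairs $(i,j)$ and $(i',j')$, with $i$ arbitrarily large, whose polynomials $S$ and $S'$ satisfy $t^*(S)<t^*(S')$. We mark with a prime all quantities attached to $(i',j')$. Lemma \ref{lem:gelfond} and \eqref{eq:S} give
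\[
 (1.8\,nv-b)a_i\le mn\,b'a_{i'}+(m'n-1)\,ba_i+\cO(1),
\]
that is
\begin{equation}
\label{eq:link}
 1.8\,va_i\le m\,b'a_{i'}+m'\,ba_i+\cO(1).
\end{equation}

The upper bound for $b$ in \eqref{eq:mb} is an increasing function of $p$. So, if $(i',j')$ is of type II with $i'=j$, we have
\[
 b'a_{i'}\le\big(0.51-0.29\,\varphi(m')\big)a_j.
\]
If it is of type I with $a_{i'}\le1.1\,a_j$, we have $b'a_{i'}\le1.1\big(0.45-0.35\,\varphi(m')\big)a_j$, which is stronger. In both cases, the first inequality in \eqref{eq:phi} yields $b'a_{i'}\le(0.54-0.58\,m')a_j$. Since $a_j=(1+v)a_i$, the estimate \eqref{eq:link} becomes
\begin{equation}
\label{eq:final}
 1.8\,v\le F(m')+\cO(1/a_i),
 \quad\text{where}\quad
 F(z)=m(1+v)(0.54-0.58\,z)+bz.
\end{equation}
The function $F$ is affine and $0\le m'\le0.34$. Thus it suffices to estimate $F$ at the two end points. By \eqref{eq:mb}, we have
\[
 F(0)\le 0.54\times3.3\,v=1.782\,v.
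\]
For the other end point, write $v=0.1+y$ with $y\ge0$. Then $p\le0.4+y$, and so $b\le0.4(1-\varphi(m))+y(1+\varphi(m))$. This gives
\begin{align*}
 F(0.34)&\le 0.35\,m(1.1+y)+0.34\,b\\
 &\le 0.136\big(1+3m-\varphi(m)\big)+y\big(0.35\,m+0.34+0.34\,\varphi(m)\big),
\end{align*}
where we used $0.35\times1.1\le 3\times0.136$. By \eqref{eq:phi}, the first term is at most $0.136\times1.3=0.1768$. The coefficient of $y$ is less than $1$, because $m\le0.34$ and $\varphi(0.34)=1.0625$. Therefore
\[
 F(0.34)\le0.1768+y\le1.768\,v.
\]
Thus \eqref{eq:final} implies that $0.018\,v\ll1/a_i$. As $v\ge0.1$, this fails for large $i$, and Part (i) of Theorem \ref{thm:main} is proved.

\section{Proof of the second part of the main theorem and consequences}
\label{sec:ii}

We use the inequality
\begin{equation}
\label{eq:BS}
 \min\{w_k(\xi),\hw_n(\xi)\}\le k+n-1
\end{equation}
of Bugeaud and Schleischitz \cite[Theorem 2.3]{BS}, which holds for all positive integers $k,n$ and each transcendental real $\xi$.

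\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We may assume that $w_g(\xi)$ is finite and that $\hw_n(\xi)>2n-g-2$. For $k=n-g-1$, the inequality \eqref{eq:BS} then gives $w_k(\xi)\le2n-g-2$. Choose $w$ and $\epsilon>0$ with $w_k(\xi)+\epsilon<w<\hw_n(\xi)$. For $l\in\{k,g\}$ and each non-zero $Q\in\bZ[x]_{\le l}$, we have
\begin{equation}
\label{eq:measure}
 |Q(\xi)|\gg M(Q)^{-w_l(\xi)-\epsilon},
\end{equation}
where the implied constants may now also depend on $\epsilon$.

For each large $X$, there is a non-zero $P\in\bZ[x]_{\le n}$ with $M(P)\le X$ and $|P(\xi)|\le X^{-w}$. If all its irreducible factors had degree at most $k$, then \eqref{eq:measure} would give $|P(\xi)|\gg X^{-w_k(\xi)-\epsilon}$, which is false for large $X$. So $P=GQ$ with $G$ irreducible and $Q\in\bZ[x]_{\le g}$. Applying \eqref{eq:measure} to $Q$, we find that
\[
 M(G)\le X \et |G(\xi)|\ll X^{-w+w_g(\xi)+\epsilon}.
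\]
Thus $w-w_g(\xi)-\epsilon\le\hw_n^{\irr}(\xi)\le(9n-4)/5$. We conclude by letting $\epsilon$ tend to $0$ and $w$ tend to $\hw_n(\xi)$.
\end{proof}

To pass to simultaneous approximation, we need a transference inequality. We claim no novelty for it. The linear independence on which it rests is found in work of D.~Badziahin \cite{Ba} (see also \cite{PR}), and builds on arguments from \cite{DS}. We give the full proof for convenience.

\begin{prop}
\label{prop:transfer}
Let $N$ be an integer with $n/2<N<n$, and suppose that $1/N<\lambda<\hl_n(\xi)$. Then
\[
 2N-n\le\big(1-(n-N)\lambda\big)\,\hw_N(\xi).
\]
\end{prop}

\begin{proof}
Put $\ell=n-N$. The minimal points for \eqref{eq:simult} form a sequence $(\uz_i)_{i\ge1}$ in $\bZ^{n+1}$ with first coordinates $1\le X_1<X_2<\cdots$, such that $L(\uz_i)$ decreases and $L(\uz_i)\le X_{i+1}^{-\lambda}$ for large $i$. For $\uz=(z_0,\dots,z_n)$ and $P=\sum_{j\le n} p_jx^j$, write $\langle\uz,P\rangle=\sum z_jp_j$, so that
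\begin{equation}
\label{eq:pairing}
 \langle\uz,P\rangle=z_0P(\xi)+\cO(\|P\|L(\uz)).
\end{equation}
Let $r_i$ be the smallest integer $r\ge0$ for which some non-zero $Q\in\bZ[x]_{\le r}$ satisfies
\begin{equation}
\label{eq:rec}
 \langle\uz_i,x^jQ\rangle=0\qquad(0\le j\le n-r).
\end{equation}
We have $r_i\ge1$, and we claim that $r_i>\ell$ for each large $i$.

Suppose that $i$ is large and that $r=r_i\le\ell$. Write $\uz_i=(z_0,\dots,z_n)$, and let $Q_i$ be a primitive solution of \eqref{eq:rec}. By minimality of $r$, the $r$ vectors $(z_k,\dots,z_{k+n-r+1})$ with $0\le k<r$ are linearly independent. They are the rows of a matrix whose maximal minors are $\ll X_iL(\uz_i)^{r-1}$. Its kernel has dimension $n-2r+2$ and contains the polynomials $x^jQ_i$ with $0\le j\le n-2r+1$. By Gauss's lemma, these form a basis of its integer points. Thus $Q_i$ is unique up to sign, and Lemma \ref{lem:minors} gives
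\[
 \|Q_i\|^{n-2r+2}\ll X_iL(\uz_i)^{r-1}\le X_i^{1-(r-1)\lambda}.
\]
By \eqref{eq:pairing} and \eqref{eq:rec}, we have $X_i|Q_i(\xi)|\ll\|Q_i\|L(\uz_i)$. Applying \eqref{eq:pairing} to $\uz_{i-1}$, we deduce that, for $0\le j\le n-r$,
\[
 |\langle\uz_{i-1},x^jQ_i\rangle|\ll\|Q_i\|L(\uz_{i-1})
 \ll X_i^{(1-(n-r+1)\lambda)/(n-2r+2)}.
\]
The exponent is negative since $n-r+1>N$. So these integers vanish when $i$ is large enough, and then $r_{i-1}\le r_i$. If we had $r_i\le\ell$ infinitely often, the sequence $(r_i)$ would thus be ultimately non-decreasing and bounded, hence ultimately constant. By uniqueness, $Q_i$ would then be ultimately equal to $\pm Q$ for a fixed $Q\neq0$, and this would force $Q(\xi)=0$. This contradiction proves the claim.

Now let $X$ be large, and choose $i$ with $X_i\le X<X_{i+1}$. The convex body of $\bR^{N+1}$ defined by
\[
 |y_0|\le X,\qquad |y_0\xi^j-y_j|\le X^{-\lambda}\quad(1\le j\le N)
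\]
has volume $2^{N+1}X^{1-N\lambda}$. By the claim, the $\ell+1$ blocks of $N+1$ consecutive coordinates of $\uz_i$ are linearly independent. So the first $\ell+1$ minima of this body are $\ll1$. By Minkowski's second theorem, its last minimum is then $\gg X^\rho$, where $\rho=(N\lambda-1)/(N-\ell)>0$. By Mahler's duality theorem, the first minimum of the polar body is $\ll X^{-\rho}$ (see \cite[Chapter VIII]{C} for both results). This provides a non-zero $P=\sum p_jx^j\in\bZ[x]_{\le N}$ with
\[
 |P(\xi)|\ll X^{-1} \et \max_{1\le j\le N}|p_j|\ll X^\kappa,
 \quad\text{where}\quad \kappa=\lambda-\rho=\frac{1-\ell\lambda}{2N-n}.
\]
As $\xi$ is transcendental, $P$ cannot stay in a finite set as $X$ grows. Hence $\kappa>0$ and $\hw_N(\xi)\ge1/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
If $\xi$ is a $U$-number, then \eqref{eq:BS} gives $\hw_n(\xi)\le n+k-1$ for a fixed $k$, and the first inequality holds for any $\theta>1$. If $\xi$ is an $S$-number, we apply Theorem \ref{thm:main}(ii) with $g=\lfloor n/(5\sigma+5)\rfloor$. As $n\to\infty$, both terms in the maximum are at most $(\theta+o(1))n$ with $\theta=2-1/(5\sigma+5)$.

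Put $\eta=\sqrt{\theta-1}$, so that $0<\eta<1$. Suppose that $y$ is a real number with $1+\eta<y<\limsup n\hl_n(\xi)$. For infinitely many $n$, Proposition \ref{prop:transfer} applies with $\lambda=y/n$ and $N=\lceil n/(1+\eta)\rceil$. Dividing its conclusion by $N$ and letting $n$ tend to infinity, we obtain
\[
 1-\eta\le\theta\Big(1-\frac{\eta y}{1+\eta}\Big),
 \quad\text{that is}\quad
 y\le\frac{(1+\eta)^2}{\theta}=1+\frac{2\eta}{\theta}.
\]
Since $1+\eta\le1+2\eta/\theta$, this proves that $\limsup n\hl_n(\xi)\le1+2\eta/\theta$. This bound is less than $2$ because $\theta=1+\eta^2>2\eta$.

Finally, choose $c$ with $1+2\eta/\theta<1/c<2$, so that $\hl_{n-1}(\xi)<1/(cn)$ for each large $n$. By \cite[Lemma 1]{DS}, whenever $\lambda>\hl_{n-1}(\xi)$, there are infinitely many algebraic integers $\alpha$ of degree at most $n$ with $|\xi-\alpha|\ll H(\alpha)^{-1-1/\lambda}$, the implied constant being independent of $\alpha$. The choice $\lambda=1/(cn)$ gives the last assertion.
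\end{proof}

\end{document}
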